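\documentclass[a4paper]{amsart}

\usepackage{amsthm, amssymb, amsmath, amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EEo}{\mathbf{E}^\omega}
\newcommand{\PPo}{\mathbf{P}^\omega}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\esc}{esc}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{Var}

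\title[Weakly disordered planar environments]{Invariance principle for the random walk in a weakly disordered planar environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quenched invariance principle for the nearest-neighbour random walk in an i.i.d.\ isotropic environment on $\Z^2$, when the disorder is small. The walk is not assumed to be reversible or balanced. This extends the theorem of Bricmont and Kupiainen to the critical dimension. The proof is an induction on scales, in which the variance of the effective drift at scale $L$ is shown to decay at least like $1/\ln L$. We also obtain a logarithmic rate of homogenization, and an ergodic theorem for the environment viewed by the particle.

\bigskip
\noindent \textsc{R\'esum\'e.} Nous d\'emontrons un principe d'invariance presque s\^ur pour la marche al\'eatoire en milieu i.i.d.\ isotrope sur $\Z^2$, \`a faible d\'esordre. Ceci \'etend le th\'eor\`eme de Bricmont et Kupiainen \`a la dimension critique. Nous obtenons aussi une vitesse d'homog\'en\'eisation logarithmique, et un th\'eor\`eme ergodique pour l'environnement vu par la particule.
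\end{abstract}
\maketitle

\section{Introduction}

Over long distances, a random walk in a random environment often resembles a Brownian motion with deterministic covariance. Most proofs of this fact start from an invariant measure for the environment viewed by the particle. Such a measure is explicit for walks among random conductances \cite{KV} and for doubly stochastic walks \cite{To}, and it can be built by compactness for balanced walks \cite{La}. For conductances, Mourrat \cite{Mo} asked how fast this equilibrium is approached, as a way to find the scale at which the medium may be replaced by a homogeneous one. He proved a polynomial decay of the variance. Optimal exponents were obtained in \cite{GNO,dBM}, and the reversible theory is now well developed \cite{AKM}.

Much less is known when the transition probabilities are simply drawn independently at each site. There is then no invariant measure to start from. Suppose that the law of the environment is isotropic, so that the local drift is centred. The average of this drift over a box of size $L$ in $\Z^d$ is of order $L^{-d/2}$. During the time $L^2$ needed to cross the box, it displaces the walk by $L^{2-d/2}$. This dominates the diffusive displacement when $d=1$, and the walk is then strongly subdiffusive \cite{Si}. It is negligible when $d \ge 3$, and in that case Bricmont and Kupiainen \cite{BK} proved an invariance principle at small disorder. Other approaches and extensions can be found in \cite{SZ,BZ,BB,Fe}. All of them assume that $d \ge 3$, and use the resulting contraction of the disorder from one scale to the next.

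In dimension two there is no such contraction. Formal expansions by Derrida and Luck \cite{DL} and by Fisher \cite{Fi} predict that a nonlinear effect makes the disorder decay logarithmically, and that the walk is diffusive. To our knowledge, this prediction had not been proved. It cannot be settled by dimensional considerations, since a divergence-free drift with the same scaling makes the motion superdiffusive \cite{CHT,CMOW,ABK}. Our purpose is to prove that the walk is indeed diffusive.

Let us describe the setting. We write $\mathcal U = \{\pm e_1,\pm e_2\}$ for the unit vectors of $\Z^2$, and fix $\kappa \in (0,1/4)$. An \emph{environment} is a family $\omega = (\omega_x)_{x \in \Z^2}$ of probability vectors on $\mathcal U$ whose entries are at least $\kappa$. The set of environments is $\Omega$, and $(\theta_x \omega)_y = \omega_{x+y}$. Under $\PPo_x$, the Markov chain $(X_n)_{n \ge 0}$ starts from $x$ and jumps from $y$ to $y+e$ with probability $\omega_y(e)$. Its generator is
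$$
\L u(x) = \sum_{e \in \mathcal U} \omega_x(e) \, (u(x+e)-u(x)).
$$
The environment has law $\P$. We write $\EEo_x$ and $\E$ for the expectations, and $\ov{\E} = \E \EEo_0$. The environment viewed by the particle is $\omega(n) = \theta_{X_n} \omega$.

As in \cite{BK,SZ,BZ}, we argue by induction on the scale. We go from a scale $\ell$ to a scale $L$, with $L/\ell$ close to $(\ln L)^{10}$. The argument has four ingredients.

First, we describe the medium at scale $\ell$ by the defect in the mean value property of its harmonic functions. This defect is a random kernel with finite range of dependence, and it is small in total variation. It can therefore be used directly in a perturbative expansion.

Second, the defect is of order $(\ln L)^{-1/2}$, which is much larger than $\ell/L$, so that the expansion cannot be controlled by deterministic bounds. We show that each of its terms is only logarithmically divergent, by finding two disjoint spanning trees in each diagram. The large ratio of scales has the advantage that an isolated bad box has almost no effect.

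Third, the expansion contains terms coming from the scale $\ell$ which we cannot compute, and whose bounds exceed the effect we are looking for. We eliminate them by expanding two intrinsic quantities, the velocities of the walk on tori of sizes $L/2$ and $L$, from the \emph{same} scale $\ell$. The difference of their variances is explicit to leading order, and it is negative.

Fourth, the time spent in traps is controlled by a planar percolation argument, which only requires qualitative information on the smaller scales.

The use of the velocity in a periodized medium comes from \cite{DL}, and the negative coefficient that we find is the one computed formally in \cite{DL,Fi}. The resummation of self-energy insertions in section~\ref{s:expansion} is a standard device of field theory. Approximating solutions by harmonic functions is a basic tool of quantitative homogenization \cite{AKM}.

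\section{Statement of the main results}
\label{s:statement}

We consider the following hypotheses. The first one is assumed throughout.

\medskip
\noindent \textbf{Assumption $(\mathfrak I)$:} The vectors $(\omega_x)_{x \in \Z^2}$ are i.i.d., and their law is invariant under the rotation of $\mathcal U$ by $\pi/2$.

\noindent \textbf{Assumption $(\mathfrak S_\eps)$:} One has $\E\big[\sum_{e \in \mathcal U} |\omega_0(e) - 1/4|\big] \le \eps$.

\begin{thm}
\label{main:ip}
There exists $\eps = \eps(\kappa) > 0$ such that, under assumption $(\mathfrak S_\eps)$, the following holds for some deterministic $\ov\sigma > 0$. For $\P$-almost every $\omega$, the law of $(n^{-1/2} X_{\lfloor nt \rfloor})_{t \ge 0}$ under $\PPo_0$ converges to that of a Brownian motion with covariance matrix $\ov\sigma^2 \mathrm{Id}$.
\end{thm}

The quantitative version of this result is stated on a torus. For an integer $L$, let $\omega^L$ be the $L$-periodic environment that agrees with $\omega$ on $[-L/2,L/2)^2$. In this environment, and for any $L$-periodic function $F$, the equation
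\begin{equation}
\label{cell}
L^2 \L u = F - c
\end{equation}
has a periodic solution $u$ for exactly one constant $c$. This constant is the mean of $F$ under the invariant probability of the walk on the torus, and $u$ is unique up to an additive constant. We say that $\omega^L$ is \emph{$(s,\zeta)$-accurate} if, for every $f \in C^6(\R^2/\Z^2)$, equation \eqref{cell} with $F = (\Delta f)(\cdot/L)$ has a solution such that
$$
\|u - s f(\cdot/L)\|_\infty + |c| \le \zeta \|f\|_{C^6}.
$$
This expresses that $L^2 \L$ is close to $s^{-1}\Delta$. We let $v_L$ be the first coordinate of the velocity of the walk in $\omega^L$, that is, the number such that $\L(x_1+\phi) = v_L$ for some periodic $\phi$. The strength of the disorder at scale $L$ is measured by
$$
V_L = \E\left[\min(1, L^2 v_L^2)\right].
$$

\begin{thm}
\label{main:rate}
For every $\gamma < 1/2$, there exists $\eps = \eps(\kappa,\gamma) > 0$ such that, under assumption $(\mathfrak S_\eps)$ and for all $L$ large enough,
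$$
\P\left[\omega^L \text{ is not } \big(2/\ov\sigma^2, (\ln L)^{-\gamma}\big)\text{-accurate}\right] \le (\ln L)^{-100}.
$$
Moreover, $V_L \ln L$ converges as $L$ tends to infinity, and its limit is either $0$ or $\pi \ov\sigma^4$.
\end{thm}

An equilibrium for the environment viewed by the particle is obtained as a consequence of the proof.

\begin{thm}
\label{main:env}
Under the hypothesis of Theorem~\ref{main:ip}, the process $(\omega(n))_{n \ge 0}$ has an invariant probability measure $\Q$ with the following property. For every continuous $\varphi : \Omega \to \R$ depending on finitely many sites, there exists $C$ such that for all $n \ge 2$,
$$
\ov\E\left[\Big(\frac1n \sum_{k<n} \varphi(\omega(k)) - \Q[\varphi]\Big)^2\right] \le \frac{C}{(\ln n)^{1/5}}.
$$
\end{thm}

\noindent \textbf{Remarks.} Assumption $(\mathfrak S_\eps)$ allows for strong but rare impurities. For balanced environments, $V_L=0$. We expect the limit $\pi\ov\sigma^4$ to be the generic one in Theorem~\ref{main:rate}, but we do not prove this. We make no claim on the absolute continuity of $\Q$.

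\medskip
We now state the induction hypothesis. Let $u$ solve \eqref{cell} with $F = (\Delta f)(\cdot/L)$ and $f(x) = \cos(2\pi x_1)$, and define
$$
S_L = \frac{2}{L^2} \sum_{x \in \Z^2/L\Z^2} f(x/L) u(x), \qquad s_L = \E\left[\max(0,\min(S_L,10))\right].
$$
If $\omega^L$ is $(s,\zeta)$-accurate, then $|S_L - s| \le C\zeta$. We fix $\delta \in (0,1/100]$ and set $\eta_L = (\ln L)^{-1/2+\delta}$.

\medskip
\noindent \textbf{Property $\mathrm H(L)$:} One has $s_L \in [3,5]$, $V_L \le 2/\ln L$, and
\begin{equation}
\label{Hacc}
\P\left[\omega^L \text{ is not } (s_L,\eta_L)\text{-accurate}\right] \le (\ln L)^{-100}.
\end{equation}

Sections~\ref{s:mean} and \ref{s:traps} turn accuracy into a mean value property and into a bound on exit times. The expansion is set up in section~\ref{s:expansion}. It is applied to $s_L$ and $V_L$ in section~\ref{s:flow}, and to \eqref{Hacc} in section~\ref{s:accuracy}. In section~\ref{s:limit}, we close the induction and prove the three theorems.

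\medskip
\noindent \textbf{Further notation.} $B(x,r)$ is the open Euclidean ball, and $T_B$ is the exit time of the walk from a set $B$. We let
$$
\Theta_r(x) = r^{-2} \max_z \EEo_z[T_{B(x,4r)}],
$$
and we write $\esc_x(r,r')$ for the minimum, over $z \notin B(x,2r)$, of the $\PPo_z$-probability that the walk does not visit $B(x,r)$ up to time $T_{B(x,r')}$. Constants denoted by $C$ may change from line to line. They may depend on $\kappa$, on $\delta$, and on fixed integers such as the order of a moment. Until the induction is complete, they never depend on the scale or on the law $\P$.

\section{From accuracy to a mean value property}
\label{s:mean}

\begin{lem}
\label{l:BM}
Consider a sequence of $L_j$-periodic environments which are $(s^{(j)},\zeta_j)$-accurate, where $L_j \to \infty$, $\zeta_j \to 0$ and $s^{(j)} \to s > 0$. If the walk starts from $x_j$ and $x_j/L_j \to x$, then $(X_{\lfloor L_j^2 t \rfloor}/L_j)_{t \ge 0}$ converges in law to the Brownian motion with generator $s^{-1}\Delta$ started from $x$.
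\end{lem}
\begin{proof}
For every smooth $f$ on $\R^2/\Z^2$, accuracy provides functions $u_j$ such that $u_j \to sf$ and $L_j^2 \L u_j \to \Delta f$ uniformly. Smooth functions form a core for $\Delta$. The convergence on the torus thus follows from \cite[Theorems 1.6.5 and 4.2.12]{EK}. It lifts to the plane since the size of the jumps tends to $0$.
\end{proof}

We fix an integer $N \ge 2$ such that $\ln 2/\ln(2N) > N^{-1/10}$. Given $c_* > 0$, a site $x$ and an integer $r \ge 1$, we say that $(x,r)$ is \emph{regular} if the following conditions hold.
\begin{enumerate}
\item[(R1)] From any point of $B(x,r)$, with probability at least $c_*$, the walk draws a circuit surrounding $B(x,r)$ before leaving $B(x,4r)$.
\item[(R2)] For each $e \in \mathcal U$, from any point of $x+[0,r)^2$, with probability at least $c_*$, the walk reaches $x+re+[0,r)^2$ before leaving $B(x,4r)$.
\item[(R3)] $\Theta_r(x) \le 1/c_*$.
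\item[(R4)] $\esc_x(r,2Nr) \ge N^{-1/10}$.
\end{enumerate}
This property depends only on the environment in $B(x,2Nr)$.

\begin{lem}
\label{l:regular}
There exist absolute constants $c_*,\zeta_*>0$ and an integer $r_*$ such that, if $r \ge r_*$ and $(\theta_x\omega)^{10Nr}$ is $(s,\zeta_*)$-accurate for some $s \in [3,5]$, then $(x,r)$ is regular.
\end{lem}
\begin{proof}
Consider Brownian motion with generator $s^{-1}\Delta$, and take $r=1$. The events in (R1) and (R2), as well as the event of leaving $B(x,4)$ before time $1$, contain open tubes around suitable curves. The probabilities of these tubes are at least some $2c_*>0$, uniformly in $s \in [3,5]$ and in the starting point. The probability in (R4) is at least $\ln 2/\ln(2N)$. By Lemma~\ref{l:BM} and compactness, the corresponding probabilities for the walk are at least $c_*$ and $N^{-1/10}$ if $r_*$ is large and $\zeta_*$ is small. Condition (R3) then follows from the Markov property at multiples of $r^2$.
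\end{proof}

Let $\rho$ be a smooth radial probability density with compact support in $B(0,1)$, and let $D = \frac14 \int |x|^2 \rho(x) \, \dd x$. For a large integer $\ell$, let $\rho_\ell$ be the probability on $\Z^2$ proportional to $\rho(\cdot/\ell)$. We also write $\rho_\ell$ for the associated convolution operator. With $\nu_x(z) = \mathbf 1_{z=x} - \rho_\ell(z-x)$ and $T = T_{B(x,4\ell)}$, we define two operators by
$$
A_\ell u(x) = \sum_z \nu_x(z) \, \EEo_z[u(X_T)], \qquad
\cT_\ell F(x) = \ell^{-2} \sum_z \nu_x(z) \, \EEo_z\Big[\sum_{n<T} F(X_n)\Big].
$$
By optional stopping, every function $u$ on $\Z^2$ satisfies
\begin{equation}
\label{coarse}
(I - \rho_\ell) u = A_\ell u - \cT_\ell(\ell^2 \L u).
\end{equation}
The kernels $A_\ell(x,\cdot)$ and $\cT_\ell(x,\cdot)$ depend only on the environment in $B(x,4\ell)$. The first has total mass zero, and its total variation $\|A_\ell(x)\| = \sum_y |A_\ell(x,y)|$ is at most $2$. The second satisfies $\|\cT_\ell(x)\| \le 2\Theta_\ell(x)$. We set $\tau_\ell = \cT_\ell 1$.

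\begin{prop}
\label{p:mean}
There exist absolute constants $C_0,\zeta_0>0$ such that the following holds for $\ell^{-1/2} \le \zeta \le \zeta_0$ and $s \in [3,5]$. Assume that $\omega^{20\ell}$ is $(s,\zeta)$-accurate, and that $(x,r)$ is regular for every power of two $r \in [\zeta\ell,\ell]$ and every $x \in \frac r2 \Z^2 \cap B(0,4\ell)$. Then for every $x \in B(0,\ell)$,
$$
\|A_\ell(x)\| \le C_0 \zeta \qquad \text{and} \qquad |\tau_\ell(x) - Ds| \le C_0 \zeta.
$$
\end{prop}
\begin{proof}
We measure lengths in units of $\ell$. A function is \emph{$\omega$-harmonic} in a set if $\L u = 0$ at the sites of this set. Bounds on such a function refer to these sites and their neighbours.

\emph{Step 1.} For every $f \in C^6$ supported in $B(0,8)$, there is a function $u$ such that
\begin{equation}
\label{corrected}
\ell^2 \L u = \Delta f \ \text{ in } B(0,6), \qquad |u - sf| \le C \zeta \|f\|_{C^6} \ \text{ in } B(0,7).
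\end{equation}
Indeed, accuracy gives this up to a constant of size $C\zeta\|f\|_{C^6}$ in the equation. Fix such a function $f_0$, equal to $|x|^2/4$ in $B(0,7)$. For $f_0$, we get a bounded function $u_0$ for which $\ell^2 \L u_0$ is a constant close to $1$ in $B(0,6)$. Adding a multiple of $u_0$ removes the unwanted constant.

\emph{Step 2.} We use a classical planar argument (see for instance \cite{YY}). Let $(x,r)$ be regular, let $u$ be $\omega$-harmonic in $B(x,4r)$ with minimum $0$, and let $y,z \in B(x,r)$. By the maximum principle, there is a path from $y$ to the complement of $B(x,4r)$ along which $u \ge u(y)$. By (R1), the walk from $z$ meets it before leaving $B(x,4r)$ with probability at least $c_*$. Hence $u(z) \ge c_* u(y)$, and $u(y)-u(z) \le (1-c_*) \max u$.

We iterate this over the available scales. There is an absolute $\alpha \in (0,1)$ such that, if $a<a' \le 3$ and $u$ is $\omega$-harmonic in $B(0,a')$ with $|u| \le 1$, then
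\begin{equation}
\label{holder}
|u(y)-u(z)| \le C \left(|y-z|^\alpha + \zeta^\alpha\right) \qquad (y,z \in B(0,a)).
\end{equation}
Here and in the next step, $C$ depends on $a'-a$.

\emph{Step 3.} Let $5/2 \le a<a' \le 3$, let $a_1 = (a+a')/2$, and let $u$ be as above. We apply \eqref{holder} in a ball slightly larger than $B(0,a_1)$. The function $y \mapsto \min_z (u(z) + C|y-z|^\alpha)$ is then bounded in $C^\alpha$, and is within $C\zeta^\alpha$ of $u$. Let $h$ be the harmonic function in the disc $B(0,a_1)$ that agrees with it on the circle. Then $h$ is bounded in $C^\alpha$ on the closed disc.

Set $\mu = \zeta^{1/7}$. The function $h((1-\mu)\,\cdot)$ is harmonic in $B(0,a_1+2\mu)$. We multiply it by a cutoff equal to $1$ on $B(0,a_1+\mu/2)$ and supported in $B(0,a_1+\mu)$, and obtain a function of $C^6$ norm at most $C\mu^{-6}$. By \eqref{corrected}, it is within $C\zeta\mu^{-6}$ of a function that is $\omega$-harmonic in $B(0,a_1)$. The maximum principle yields
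$$
|u-h| \le C(\mu^\alpha + \zeta\mu^{-6}) \le C\zeta^{\alpha/7} \qquad \text{in } B(0,a_1).
$$
We now apply \eqref{corrected} to the product of $h$ with a fixed cutoff supported in $B(0,a_1)$. This gives a function $u_h$ which is $\omega$-harmonic in $B(0,a)$ and within $C\zeta$ of $h$ there. Thus, in $B(0,a)$,
$$
u = h + O(\zeta) + u_1, \qquad \text{where } u_1 = u - u_h \text{ is $\omega$-harmonic and } |u_1| \le C\zeta^{\alpha/7}.
$$

\emph{Step 4.} We repeat Step 3 with $u_1$ in place of $u$, and so on. After $\lceil 7/\alpha \rceil$ steps, with radii equally spaced between $3$ and $5/2$, we find the following. If $u$ is $\omega$-harmonic in $B(0,3)$ and $|u| \le 1$, then $u$ is within $C\zeta$ of a harmonic function in $B(0,5/2)$. Since $\rho$ is radial, it follows that $|(I-\rho_\ell)u| \le C\zeta$ in $B(0,1)$.

For $x \in B(0,1)$, this applies to every $\omega$-harmonic function in $B(x,4)$ whose boundary values are bounded by $1$. By \eqref{coarse}, it means that $\|A_\ell(x)\| \le C\zeta$. Finally, we apply \eqref{coarse} to the function given by \eqref{corrected} for $f=f_0$. The left-hand side is $-Ds+O(\zeta)$, and the right-hand side is $O(\zeta) - \tau_\ell(x)$.
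\end{proof}

\section{Traps}
\label{s:traps}

\begin{prop}
\label{p:traps}
For every $M \ge 10$, there exist $q>0$ and $t_0$, depending only on $M$ and $\kappa$, such that the following holds. If
\begin{equation}
\label{hyptraps}
\P[(0,r) \text{ is not regular}] \le q
\end{equation}
for all integers $r \in [r_*,5R]$, then $\P[\Theta_r(0) > t] \le t^{-M}$ for all integers $r \in [1,R]$ and all $t \ge t_0$.
\end{prop}

We begin with the cost $U_r = -\ln \esc_0(r,2Nr)$ of crossing one annulus. The way we bypass the bad regions is familiar from the study of the chemical distance in percolation \cite{AP}.

\begin{lem}
\label{l:annulus}
For every $\beta>0$, if $q$ is small enough, then the hypothesis of Proposition~\ref{p:traps} implies that $\E[e^{\beta U_r}] \le 2N^{\beta/10}$ for all integers $r \in [r_*,5R]$.
\end{lem}
\begin{proof}
We show that for some constants $n_0,C_1,c_1>0$ and all integers $n \ge n_0$,
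\begin{equation}
\label{tailU}
\P[U_r > C_1 n] \le (Cq^{c_1})^n.
\end{equation}
This suffices, since by (R4) we then have
$$
\E[e^{\beta U_r}] \le N^{\beta/10} + q e^{\beta C_1 n_0} + \sum_{n \ge n_0} e^{\beta C_1(n+1)} (Cq^{c_1})^n.
$$

By ellipticity, $U_r \le Cr$, so \eqref{tailU} holds for $n > r/r_*$ if $C_1$ is large. Otherwise, let $r' = \lfloor r/n \rfloor \ge r_*$. We tile the plane with the squares $x+[0,r')^2$, $x \in r'\Z^2$, and call a square regular if $(x,r')$ is. Two squares \emph{touch} if their closures meet, and connectedness refers to this relation. Regularity has a bounded range of dependence in units of $r'$, and a given square belongs to at most $C^k$ connected sets of $k$ squares. Outside an event of probability $(Cq^{c_1})^n$, we thus have the following property: in any finite connected set of at least $n/100$ squares that meets $B(0,4Nr)$, more than half of the squares are regular. We assume that this holds.

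Let $2r \le |z| < 2Nr$, and consider the radial segment from $z$ to the circle of radius $3Nr$. It meets between $n/100$ and $Cn$ squares. We add to these squares all the connected components of irregular squares that touch them. Each component has fewer than $n/100$ squares, and the resulting set $\mathcal C$ has at most $2Cn$ squares. By planarity, $\mathcal C$ is surrounded by a circuit of squares, consecutive ones sharing a side, which lie outside $\mathcal C$ and touch it (see \cite[Chapter 2]{Ke}). These squares are regular, and there are at most $16Cn$ of them. If $n_0$ is large, the circuit and the region it encloses lie within distance $r/10$ of the segment.

The walk started from $z$ reaches the circuit almost surely. By (R2), it then follows the circuit up to a square outside $B(0,2Nr)$ with probability at least $c_*^{16Cn}$, without visiting $B(0,r)$. This proves \eqref{tailU}.
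\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:traps}]
Let $1 \le r' \le r \le R$ be integers, and let $t \ge r/r'$. Let $j$ be the smallest integer such that $2N^j r' \ge 10r$. By the strong Markov property,
$$
\esc_0(r',10r) \ge \exp\Big(-\sum_{i<j} U_{N^i r'}\Big).
$$
The terms with $i$ even are independent, and so are those with $i$ odd. Those with $N^i r' < r_*$ have a bounded sum. By the Cauchy--Schwarz inequality and Lemma~\ref{l:annulus},
$$
\E\left[\esc_0(r',10r)^{-\beta/2}\right] \le C (2N^{\beta/10})^{j/2} \le C t^{1/2+\beta/20}.
$$
Choosing $\beta = 30M$, we get
\begin{equation}
\label{tailesc}
\P\left[\esc_0(r',10r) < t^{-1/4}\right] \le C t^{-2M}.
\end{equation}

We cover $B(0,4r)$ with the balls $B(z,r')$, $z \in r'\Z^2 \cap B(0,5r)$. After each entrance in $B(z,r')$, the walk leaves $B(z,4r')$ in mean time at most $r'^2 \Theta_{r'}(z)$. It then leaves $B(0,4r)$ before coming back to $B(z,r')$ with probability at least $\esc_z(r',10r)$. Hence
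\begin{equation}
\label{recTheta}
\Theta_r(0) \le \Big(\frac{r'}{r}\Big)^2 \sum_z \frac{\Theta_{r'}(z)}{\esc_z(r',10r)}.
\end{equation}

We now argue by induction on $r$. For $r<r_*$, the variable $\Theta_r(0)$ is bounded. For $t_0 \le t \le t_0^2$, the claim follows from (R3), provided $t_0 > 1/c_*$ and $q \le t_0^{-2M}$. Let $t>t_0^2$ and $r' = \lceil r/t \rceil$. There are at most $Ct^2$ terms in \eqref{recTheta}. By \eqref{tailesc}, all the denominators are at least $t^{-1/4}$, outside an event of probability $Ct^{2-2M}$. If $r'=1$, this gives $\Theta_r(0) \le Ct^{1/4}$.

If $r' \ge 2$, then $r/r' \ge t/2$, and the induction hypothesis applies to $r'$. Outside an event of probability $Ct^{2-2M}$, all the numerators are at most $t^2$. Outside an event of probability $(Ct^{2-M/2})^4$, there are no four disjoint balls $B(z,4r')$ with $\Theta_{r'}(z) > t^{1/2}$, so that at most $C$ numerators exceed $t^{1/2}$. In this case $\Theta_r(0) \le Ct^{3/4}$.

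If $t_0$ is large, then $Ct^{3/4} \le t$, and the exceptional probabilities add up to less than $t^{-M}$.
\end{proof}

\section{A perturbative expansion}
\label{s:expansion}

Let $q$ be given by Proposition~\ref{p:traps} for $M = 200/\delta$. Let $L_0$ be a large integer, depending only on $\kappa$ and $\delta$. In this section and the next two, we fix $L > L_0^2$ and assume that
\begin{equation}
\label{standing}
\begin{array}{l}
\mathrm H(L') \text{ holds for } L_0 \le L' < L, \\
\text{\eqref{hyptraps} holds for } r_* \le r \le L_0.
\end{array}
\end{equation}
By Lemma~\ref{l:regular}, \eqref{hyptraps} then holds whenever $r \ge r_*$ and $10Nr<L$. We set
$$
\lambda = \ln L, \qquad \ell = \lfloor L/\lambda^{10} \rfloor, \qquad s = s_{20\ell}, \qquad \eta = C_0 \eta_{20\ell}.
$$
Thus $\eta$ is of order $\lambda^{-1/2+\delta}$.

We work in the environment $\omega^{L'}$, where $L'$ is any integer in $[L/2,L]$. We measure lengths in units of $\ell$. The torus $\T$ then has mesh $1/\ell$ and side $K = L'/\ell$, which is of order $\lambda^{10}$. We write $\int$ for $\ell^{-2}\sum_{x \in \T}$ and $\la \cdot \ra$ for $K^{-2}\int$. We let $w(x) = (1+|x|)^{-1}$, where $|x|$ is the distance to the origin in the torus. Note that $w \ge 1/K$ and $\int w^2 \le C \ln K$.

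The letter $\Lambda$ stands for any quantity of the form $C(\ln K)^C$. A deterministic quantity is called \emph{stable} if it is within $\Lambda/K$ of a number that does not depend on $L'$ (this number may depend on $\ell$ and $\P$). We write $Y \prec y$, or $Y = O_\prec(y)$, if for all $\gamma,k>0$ there is a constant $C$ such that $\P[|Y| > \lambda^\gamma y] \le C\lambda^{-k}$. Only finitely many values of $\gamma$ and $k$ are needed in the end, and $L_0$ is chosen accordingly.

\subsection*{The Green function}
Let $\Gamma$ be the convolution kernel on $\T$ whose Fourier multiplier is $\hat\rho_\ell/(1-\hat\rho_\ell)$ at non-zero frequencies, and $0$ at frequency zero. We extend it to real arguments by its cosine series. The operator $G = I+\Gamma$ satisfies $G(I-\rho_\ell)u = u - \la u \ra$.

\begin{lem}
\label{l:green}
There exist smooth functions $\Gamma_\infty$ and $\Gamma_0$, depending only on $\rho$, such that for $x \in [-2K/3,2K/3]^2$,
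$$
\Gamma(x) = \frac{\ln K}{2\pi D} + \Gamma_\infty(x) + \Gamma_0(x/K) + O(K^{-2}).
$$
The bound on the error also holds for its first two derivatives. The function $\Gamma_\infty$ is radial, and $\Gamma_\infty(x) + \ln|x|/(2\pi D)$ decays rapidly at infinity, together with its derivatives.
\end{lem}
\begin{proof}
By Poisson summation, $\hat\rho_\ell = \hat\rho + O(\ell^{-100})$ on $[-\pi\ell,\pi\ell]^2$. Moreover, $1-\hat\rho \ge K^{-2}/C$ at non-zero frequencies, and $\ell$ exceeds any fixed power of $K$. We may therefore replace $\hat\rho_\ell$ by $\hat\rho$, and sum over all frequencies in $(2\pi/K)\Z^2 \setminus \{0\}$. As $\hat\rho(k) = 1 - D|k|^2+\cdots$ is a smooth function of $|k|^2$, we have
$$
\frac{\hat\rho(k)}{1-\hat\rho(k)} = \frac{\hat\rho(k)}{D|k|^2} + \hat\psi(k)
$$
for a radial Schwartz function $\psi$. The second term contributes $\psi(x) + O(K^{-2})$. The first contributes the convolution of $\rho$ with the Green function of $-D\Delta$ on the continuous torus. The latter has the form $-\ln(|x|/K)/(2\pi D) + \Gamma_0(x/K)$. The lemma follows, with $\Gamma_\infty = \psi - \rho * \ln|\cdot|/(2\pi D)$.
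\end{proof}

We record three consequences. First, for $j=1,2$,
\begin{equation}
\label{greenbounds}
|\Gamma| \le C\ln K, \qquad |\nabla^j \Gamma| \le Cw^j, \qquad |\nabla^j(\Gamma-\Gamma_\infty)| \le CK^{-j},
\end{equation}
the last bound holding in the square of the lemma. Second, for $i=1,2$,
\begin{equation}
\label{bubble}
\int (\partial_i\Gamma)^2 - \frac{\ln K}{4\pi D^2} \quad \text{is stable}.
\end{equation}
To see this, expand the square. The term involving only $\Gamma_\infty$ gives the logarithm plus a constant, and the others are invariant under scaling up to $O(1/K)$. Third, since $\Gamma_\infty$ is radial, we can fix an absolute constant $R_1 \ge 20$ such that
\begin{equation}
\label{radial}
\osc_{\{R_1 \le |x| \le R_1+1\}} \Gamma r \le \tfrac14 \|r\|_\infty \qquad \text{for every $r$ supported in } B(0,13).
\end{equation}

\subsection*{Truncation}
We call $x \in \T$ \emph{good} if $\|A_\ell(x)\| \le \eta$ and $|\tau_\ell(x) - Ds| \le \eta$, and \emph{bad} otherwise. This depends only on the environment in $B(x,4)$. For $\zeta = \eta_{20\ell}$, Proposition~\ref{p:mean} involves at most $C\lambda$ conditions. By \eqref{standing} and Lemma~\ref{l:regular}, each fails with probability at most $C\lambda^{-100}$. Hence a given unit ball contains a bad point with probability at most $C\lambda^{-99}$.

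Let $\cE_1$ be the event that any two bad points are within distance $12$, and that the mean exit time from every ball of radius $R_1$, from any starting point, is at most $\lambda^\delta\ell^2$. Let $\cE_0$ be the event that $\cE_1$ holds and there is no bad point. We cover $\T$ with $C\lambda^{20}$ unit balls. Using independence and Proposition~\ref{p:traps}, we get
\begin{equation}
\label{probaE}
\P[\cE_0^c] \le C\lambda^{-79}, \qquad \P[\cE_1^c] \le C\lambda^{-158}.
\end{equation}

We define $(A(x,\cdot),\tau(x))$ to be $(A_\ell(x,\cdot),\tau_\ell(x))$ if $x$ is good, and $(0,Ds)$ otherwise. We write
$$
\ov A = \E[A], \quad A' = A - \ov A, \quad \ov\tau = \E[\tau], \quad \tau' = \tau-\ov\tau, \quad W = AG.
$$
Note that $A$ and $W$ vanish on constants, and that $\int \ov A f = 0$ for every $f$.

\subsection*{Diagrams}
Let $\nabla_h f(x) = f(x+h)-f(x)$, and let $R$ be a fixed number. A random field $\xi$ on $\T$ is \emph{local} if $\xi(x)$ is a function of the environment in $B(x,R)$ seen from $x$, this function being the same for all $x$ and $L'$. An operator is \emph{admissible} if it has the form
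$$
f \mapsto \sum_{|h| \le R} a(\cdot,h) \nabla_h f, \qquad \text{with } \sum_h |a(x,h)| \le 1,
$$
where each $a(\cdot,h)$ is local, and where rotating the environment by $\pi$ changes $a(x,h)$ into $a(-x,-h)$. For every $j \ge 1$, the operator $(A/\eta)^j$ is admissible, with $R=5j$.

\begin{prop}
\label{p:diagrams}
Let $A_1,\ldots,A_n$ be admissible, let $y \in \T$, let $\varphi$ be a deterministic function and $\xi$ a local field, both bounded by $1$. Define
$$
\Xi = \int \varphi(x) \, (A_1\Gamma \cdots A_n\Gamma)(x,y) \, \dd x, \qquad \Xi' = \frac1K \int A_1\Gamma \cdots A_n\Gamma \, \xi,
$$
where $n \ge 1$ for $\Xi$ and $n \ge 0$ for $\Xi'$. For every even integer $p$,
$$
\E[\Xi^p] + \E\left[(\Xi'-\E[\Xi'])^p\right] \le \Lambda,
$$
where the constants in $\Lambda$ depend only on $n$, $p$ and $R$.
\end{prop}

We will use two results on finite multigraphs. By the theorem of Nash-Williams and Tutte \cite{NW,Tu}, there exist two edge-disjoint spanning trees as soon as every partition of the vertices into $k$ parts is crossed by at least $2(k-1)$ edges. By the theorem of Edmonds \cite{Ed}, a directed graph with a root has two edge-disjoint spanning trees as soon as at least two edges leave every non-empty set of vertices that does not contain the root.

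Suppose that a graph with $k+1$ vertices has two edge-disjoint spanning trees. Fix the position of one vertex in $\T$, and integrate over the positions of the others. We discard the edges that are in neither tree, and apply the Cauchy--Schwarz inequality to get
\begin{equation}
\label{trees}
\int \prod_{\text{edges } \{v,v'\}} w(x_v - x_{v'}) \le \Big(\int w^2\Big)^k \le \Lambda.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:diagrams}]
For $i \le j$, we have
\begin{equation}
\label{chain}
(A_i\Gamma\cdots A_j\Gamma)(x_i,x_{j+1}) = \int \sum_{h_i,\ldots,h_j} \prod_{k=i}^j a_k(x_k,h_k) \nabla_{h_k}\Gamma(x_k-x_{k+1}) \, \dd x_{i+1} \cdots \dd x_j.
\end{equation}
The expectation of a product of coefficients $a_k(x_k,h_k)$ is the sum, over the partitions of the indices, of the product of the joint cumulants of the blocks. The cumulant of a block vanishes unless its points $x_k$ are within distance $C$ of each other. Its absolute value, summed over the variables $h_k$, is at most $C$. When we bound an integral of a product of factors $w$, we may therefore treat each block as a single point. We call a set of indices \emph{closed} if it is a union of blocks.

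\emph{Step 1.} Let $\Pi_{ij}$ be the expectation of \eqref{chain}, seen as a function of $x_i-x_{j+1}$. We show by induction on $j-i$ that
\begin{equation}
\label{meanchain}
\int |\Pi_{ij}| \le \Lambda \qquad \text{and} \qquad w * |\Pi_{ij}| \le \Lambda w.
\end{equation}
Call a partition of $[i,j]$ \emph{irreducible} if no proper initial interval is closed, and let $\Sigma_{ij}$ be the contribution of these partitions. Every partition splits uniquely into consecutive irreducible ones. Hence $\Pi_{ij}$ is a sum of convolution products of kernels $\Sigma_{i'j'}$. The bounds \eqref{meanchain} are preserved by convolution, so it suffices to prove them for $\Sigma_{ij}$.

We write the last factor $\nabla_{h_j}\Gamma$ as the integral of $h_j\cdot\nabla\Gamma$ along a segment. This gives
$$
\Sigma_{ij}(x) = \int \nabla\Gamma(x+z) \cdot \mu(\dd z)
$$
for a vector-valued measure $\mu$ on the continuous torus, where $z$ lies on the segment from $x_j-x_i$ to $x_j-x_i+h_j$. By the symmetry under rotation by $\pi$, the measure $\mu$ is odd, so its total mass is zero. We claim that
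\begin{equation}
\label{firstmoment}
\int w(z)^{-1} |\mu|(\dd z) \le \Lambda.
\end{equation}

In an irreducible partition, a proper closed interval contains neither $i$ nor $j$. The maximal proper closed intervals are thus disjoint and non-adjacent. We call them \emph{gaps}. The remaining indices form the \emph{skeleton}, which has no proper closed interval for the induced order. Conversely, any such skeleton containing $i$ and $j$ can be completed by arbitrary partitions of its gaps. We fix the skeleton with its partition, and sum over the partitions of the gaps. Two consecutive indices $k<k'$ of the skeleton are then linked by $\nabla_{h_k}\Gamma$ or by $\nabla_{h_k}\Gamma * \Pi_{k+1,k'-1}$. By induction, this is bounded by $\Lambda w(x_k-x_{k'})$.

Consider the graph whose vertices are the blocks of the skeleton. It has one edge for each pair of consecutive indices, and one auxiliary edge from $j$ to $i$. The indices in a proper non-empty set of blocks cannot form a cyclic interval, since they or their complement would then form a proper closed interval. Every such set thus has at least four boundary edges. Consequently, a partition of the vertices into $k \ge 2$ parts is crossed by at least $2k$ edges. After the removal of any two edges, the graph still has two edge-disjoint spanning trees.

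If $i=j$, then \eqref{firstmoment} is clear. Otherwise, $w(z)^{-1} \le C\sum w(x_k-x_{k'})^{-1}$, where the sum runs over the pairs of consecutive indices. Each term of this sum cancels one edge. We remove this edge and the auxiliary one, and \eqref{trees} gives \eqref{firstmoment}.

Distinguishing whether $|z| \le (1+|x|)/2$ or not, we deduce from \eqref{greenbounds} that
$$
|\nabla\Gamma(x+z)-\nabla\Gamma(x)| \le C \, w(x) \, w(x+z) \, w(z)^{-1}.
$$
Since $\mu$ has mass zero, $|\Sigma_{ij}|$ is bounded by a mixture of the functions $w\, w(\cdot+z)$, with total weight $\Lambda$. Each of these functions satisfies \eqref{meanchain}. For the first bound, this is the Cauchy--Schwarz inequality. For the second, we use in addition that $w(x-x')w(x') \le w(x)(w(x-x')+w(x'))$. This completes the induction, and shows in particular that $|\E[\Xi]| \le \Lambda$.

\emph{Step 2.} The moment $\E[(\Xi-\E[\Xi])^p]$ is a sum over the partitions of $p$ rows of $n$ indices in which no row is closed. The gaps are now the maximal closed intervals contained in a row, and we sum over their partitions as before. By \eqref{meanchain}, a gap at the beginning of a row contributes a factor bounded by $\Lambda$. Each index of the skeleton is linked to the next one in its row, or to $y$ if it is the last one, by a factor bounded by $\Lambda w$.

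We obtain a directed graph whose vertices are the blocks of the skeleton and the root $y$. Consider a non-empty set of blocks. The number of edges leaving it is the number of maximal intervals formed by its indices in the rows of the skeleton. This number is at least two, because the skeleton has no closed interval. The theorem of Edmonds and \eqref{trees} give the result.

For $\Xi'$, each row has one more index, which carries $\xi(x_{n+1})$. If this index belongs to a gap, then the gap contributes a constant function. The preceding factor $\nabla_h\Gamma$ annihilates it. Otherwise, we bound the prefactor $1/K$ by $w(x_{n+1}-y)$, and we are back to the previous situation.
\end{proof}

We will also need an elementary bound. Let $r$ be a centred field such that $|r| \le 1/K$ and $r(x)$ depends only on the environment in $B(x,R)$. The cumulant of order $k$ of $\int r$ is at most $CK^{2-k}$ in absolute value, so that
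\begin{equation}
\label{linear}
\Big\|\int r\Big\|_{L^p(\P)} \le C\Big(\var\Big(\int r\Big)^{1/2} + K^{-1/3}\Big) \le C.
\end{equation}

\subsection*{Summation of the series}
Let $\|r\|_* = \int \max_{B(x,1)}|r| \, \dd x$, and define
$$
\cG r = \sum_{n \ge 0} GW^n r, \qquad m(r) = \sum_{n \ge 0} \int W^n r.
$$

\begin{cor}
\label{c:series}
For every $n \ge 0$,
\begin{equation}
\label{opbound}
\sup_{\|r\|_* \le 1} \Big(\|GW^n r\|_\infty + \Big|\int W^n r\Big|\Big) \prec \eta^n.
\end{equation}
Outside an event of probability $O(\lambda^{-k})$ for every $k$, the series $\cG$ and $m$ converge, and the terms with $n \ge 100$ contribute at most $\lambda^{-27}\|r\|_*$. In this case,
\begin{equation}
\label{solve}
(I-\rho_\ell-A)u = r \quad \Longrightarrow \quad m(r) = 0 \ \text{ and } \ u = \la u \ra + \cG r.
\end{equation}
\end{cor}
\begin{proof}
We replace each $G$ by $I+\Gamma$. Then $GW^n$ is the sum of $A^n$ and of words
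$$
A^{j_0}\,(\Gamma A^{j_1}\Gamma\cdots A^{j_k}\Gamma)\,A^{j_{k+1}},
$$
where $k,j_0,j_{k+1} \ge 0$, the other exponents are positive, and the exponents add up to $n$. The operator $A$ has norm at most $C\eta$ for both $\|\cdot\|_\infty$ and $\|\cdot\|_*$. By Proposition~\ref{p:diagrams} with $\varphi = \Gamma(x-\cdot)/(C\ln K)$, the kernel in parentheses is $O_\prec(\eta^{j_1+\cdots+j_k})$ at each point $(x,y)$. It is Lipschitz with constant $K^C$, so a union bound over a net makes this estimate uniform. The integral $\int W^n r$ is treated in the same way, with $\varphi=1$. This proves \eqref{opbound}.

Next, $\|W^{100}r\|_* \le K^2\eta\|GW^{99}r\|_\infty \prec \lambda^{-29}\|r\|_*$, which gives the statement on the series. Finally, in \eqref{solve}, the function $z = (I-\rho_\ell)u$ satisfies $\int z=0$, $u = \la u \ra + Gz$ and $(I-W)z=r$.
\end{proof}

The next observation will be used several times. By translation invariance, consider a single cumulant with one of its points fixed. All its other points are within distance $C$. If they are linked by the operators $G$ or $G\ov AG$, each placed to the right of a factor $A'$, then the result depends on $L'$ only through the values of $\nabla_h\Gamma$ and $\nabla_h\Gamma * \ov A\Gamma$ near the origin. These values are stable. For the first, this is \eqref{greenbounds}. For the second, note that the kernel of $\ov A$ is even and has mass zero, so that $|\ov A\Gamma| \le Cw^2$ and $|\ov A(\Gamma-\Gamma_\infty)| \le CK^{-2}$. In short,
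\begin{equation}
\label{single}
\text{the contribution of a single cumulant is stable.}
\end{equation}

\begin{cor}
\label{c:average}
Let $\xi$ be a local field with $|\xi| \le C$. For every $n \ge 0$,
\begin{equation}
\label{fluct}
\la W^n\xi \ra - \E\la W^n\xi \ra \prec \eta^n/K.
\end{equation}
Moreover, $K^{-2}m(\xi) = \ov m(\xi) + O_\prec(\eta^3)$, where $\ov m(\xi)$ is deterministic and does not depend on $L'$.
\end{cor}
\begin{proof}
For \eqref{fluct}, we expand $W^n$ in words and apply the bound on $\Xi'$ to the local fields $(A/\eta)^j\xi$. In $K^{-2}m(\xi)$, the terms with $n \ge 3$ add up to $O_\prec(\eta^3)$. With $\xi' = \xi-\E[\xi]$, the expectations of the first three terms are
$$
\E[\xi(0)], \qquad \E\la A'G\xi' \ra, \qquad \E\la A'G\ov AG\xi' \ra + \E\la A'GA'G\xi' \ra.
$$
Moments of order two or three of centred variables are cumulants, so these are stable by \eqref{single}.
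\end{proof}

We set $Z = \ov m(\tau)$. Since $W\tau = W\tau'$, we have $Z = Ds + O_\prec(\eta)$.

\section{Variance decay for the velocity}
\label{s:flow}

The terms of our expansions are bounded by powers of $\lambda$, so that a bound $O_\prec(y)$ on such a term also holds for its moments. Since $s_{L'}$ and $V_{L'}$ are expectations of bounded variables, \eqref{probaE} allows us to work on $\cE_0$ in this section.

We start with the effective drift. Its local version is the vector field
$$
b(x) = \sum_h A(x,x+h) \, h.
$$
By assumption $(\mathfrak I)$, it is centred. The matrix $\int \E[b_i(0)b_j(x)] \, \dd x$ is symmetric and invariant under rotation by $\pi/2$, so it equals $g \, \mathrm{Id}$ for some number $g$. This number does not depend on $L'$, and $0 \le g \le C\eta^2$.

\begin{prop}
\label{p:velocity}
For every $L' \in [L/2,L]$, we have $g = Z^2V_{L'} + O_\prec(\eta^3)$, and
\begin{equation}
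\label{flowV}
V_L = V_{L'} - \frac{s^2}{4\pi} \, V_{L'}^2 \, \ln\frac{L}{L'} + O_\prec(\eta^5).
\end{equation}
\end{prop}
\begin{proof}
In our units, there is a periodic $\phi$ such that $\ell^2\L(x_1+\phi) = \ell v_{L'}$. On $\cE_0$, equation \eqref{coarse} becomes
$$
(I-\rho_\ell-A)\phi = b_1 - \ell v_{L'}\,\tau.
$$
By \eqref{solve},
$$
L'v_{L'} = \frac{K^{-1}m(b_1)}{K^{-2}m(\tau)} = \frac{Y_1+Y_2+\cdots}{Z+O_\prec(\eta^3)}, \qquad \text{where } Y_n = K\la W^{n-1}b_1 \ra.
$$
Rotating the environment by $\pi$ changes the sign of $Y_n$. Hence $Y_n$ is centred, and $Y_n \prec \eta^n$ by \eqref{fluct}. The terms with $n>100$ are negligible by Corollary~\ref{c:series}. Since $\E[Y_1^2]=g$, we find
\begin{equation}
\label{expV}
Z^2V_{L'} = g + 2\E[Y_1Y_2] + \E[Y_2^2] + 2\E[Y_1Y_3] + O_\prec(\eta^5).
\end{equation}
This proves the first claim. We now write
$$
Y_2 = K\la A'Gb_1 \ra, \qquad Y_3 = K\la A'G\ov AGb_1 \ra + Y_3', \qquad Y_3' = K\la A'GA'Gb_1 \ra.
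$$
By \eqref{single}, $\E[Y_1Y_2]$ and $\E[Y_1(Y_3-Y_3')]$ are stable. Each of $\E[Y_2^2]$ and $\E[Y_1Y_3']$ involves four centred variables. It is thus the sum of a single cumulant, which is stable, and of three pairings.

Three of these six pairings vanish. In $\E[Y_2^2]$, pairing within each factor gives $\E[Y_2]^2=0$. In $\E[Y_1Y_3']$, pairing $Y_1$ with the first factor $A'$ leaves $\E[A'Gb_1]$, which is zero by symmetry. Pairing $Y_1$ with $b_1$ leaves the convolution operator $\E[A'GA']$, which has mass zero and so integrates to zero.

In each of the three other pairings, both factors $G$ link one pair to the other. If one of them is replaced by $I$, then the four points are close to each other and the term is stable. What remains is a combination, with weights of bounded total mass that do not depend on $L'$, of integrals
$$
\int \nabla_h\Gamma(z+y) \, \nabla_{h'}\Gamma(\pm z+y') \, \dd z \qquad (|h|,|h'|,|y|,|y'| \le C).
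$$
We subtract $\pm(h\cdot\nabla\Gamma(z))(h'\cdot\nabla\Gamma(z))$ from the integrand. By Taylor's formula and \eqref{greenbounds}, the difference is $O(w(z)^3)$, and it changes by $O(w(z)^2/K)$ when $\Gamma$ is replaced by $\Gamma_\infty$. Its integral is therefore stable.

Up to stable terms, we may thus replace each $A'G$ by $b\cdot\nabla\Gamma$, and each covariance $\E[b_i(x)b_j(x')]$ by $g\mathbf 1_{i=j}$ times a Dirac mass. That is, we compute with
\begin{gather*}
Y_2 \approx \frac1K\iint \sum_i b_i(x) \, \partial_i\Gamma(x-y) \, b_1(y), \\
Y_3' \approx \frac1K\iiint \sum_{i,j} b_i(x) \, \partial_i\Gamma(x-y) \, b_j(y) \, \partial_j\Gamma(y-z) \, b_1(z).
\end{gather*}
In $\E[Y_2^2]$, let $(x',y')$ be the variables of the second factor. The pairing $\{x,x'\}$, $\{y,y'\}$ gives $g^2\int|\nabla\Gamma|^2$. The pairing $\{x,y'\}$, $\{y,x'\}$ gives $-g^2\int(\partial_1\Gamma)^2$, since $\nabla\Gamma$ is odd. In $\E[Y_1Y_3']$, we pair $x$ with $z$, and $y$ with $Y_1$. This also gives $-g^2\int(\partial_1\Gamma)^2$. The total contribution to \eqref{expV} is
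$$
g^2\int\left(|\nabla\Gamma|^2 - 3(\partial_1\Gamma)^2\right).
$$
By \eqref{bubble}, this is $-g^2\ln K/(4\pi D^2)$ plus a stable term. Subtracting \eqref{expV} for $L'$ from \eqref{expV} for $L$, we obtain
$$
Z^2(V_L-V_{L'}) = -\frac{g^2}{4\pi D^2}\ln\frac{L}{L'} + O_\prec(\eta^5).
$$
We conclude using $g = Z^2V_{L'}+O_\prec(\eta^3)$ and $Z = Ds+O_\prec(\eta)$.
\end{proof}

For the diffusivity, no logarithm appears at second order. This is why the time scale will be exactly diffusive.

\begin{prop}
\label{p:diffusivity}
For every $L' \in [L/2,L]$, we have $s_L - s_{L'} \prec \eta^3$.
\end{prop}
\begin{proof}
Let $f(x) = \cos(2\pi x_1/K)$, let $F = -4\pi^2f$, and let $(u,c)$ solve \eqref{cell} in $\omega^{L'}$. We have $|c| \le C$, $|\nabla F| \le C/K$ and $\|\cT_\ell(x)\| \le 2\lambda^\delta$. On $\cE_0$, equation \eqref{coarse} thus reads
$$
(I-\rho_\ell-A)u = -K^{-2}\tau(F-c) + e, \qquad \|e\|_* \le C\lambda^\delta/K.
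$$
By \eqref{linear}, $\la f\tau \ra = \la f\tau' \ra \prec 1/K$. The first identity in \eqref{solve} and \eqref{opbound} then give $c \prec \eta$.

The function $f$ is an eigenfunction of $G$, with eigenvalue $K^2/(4\pi^2D)+O(1)$. In particular, \eqref{opbound} implies that $\la fW^nr \ra \prec \eta^n\|r\|_\infty$. The second identity in \eqref{solve} yields
$$
DS_{L'} = 2\sum_{n \ge 0}\la fW^n(\tau f) \ra + \frac{c}{2\pi^2}\sum_{n \ge 0}\la fW^n\tau' \ra + O_\prec(\lambda^\delta/K).
$$
Since $|\tau'| \le 2\eta$, the term that involves $c$ is $O_\prec(\eta^3)$, and
$$
DS_{L'} = 2\la \tau f^2 \ra + 2\la fW(\tau f) \ra + 2\ov\tau\la fW^2f \ra + O_\prec(\eta^3).
$$
In particular, $S_{L'} = s+O_\prec(\eta)$, so the truncation in the definition of $s_{L'}$ plays no role. The expectation of the main terms is
$$
\ov\tau + 2\ov\tau\big\la f\,(\ov AG + \ov AG\ov AG + \E[A'GA']G)f\big\ra + 2\big\la f\,\E[A'G(\tau'f)]\big\ra.
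$$

It remains to see that this is stable. The convolution kernels $\ov A$ and $\E[A'GA']$ are even, have mass zero and bounded range, and their second moments are stable by \eqref{single}. After composition with $G$, each of them therefore acts on $f$ as multiplication by a bounded stable number. Finally, $\E[A'G(\tau'f)] = \E[A'G\tau']\,f + O(1/K)$, and the constant $\E[A'G\tau']$ is stable by \eqref{single}.
\end{proof}

\section{Propagation of accuracy}
\label{s:accuracy}

The event $\cE_0$ is not likely enough for \eqref{Hacc}. We now work on $\cE_1$, where one bad region is allowed.

\begin{prop}
\label{p:accuracy}
Under \eqref{standing}, inequality \eqref{Hacc} holds at scale $L$.
\end{prop}
\begin{proof}
By Proposition~\ref{p:velocity} and $\mathrm H(\lceil L/2 \rceil)$, we have $g \le C/\lambda$. Note also that $\eta^2$, $K^{-1/3}$ and $\lambda^\delta/K$ are smaller than $\lambda^{-1/2}$.

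We take $L'=L$. Let $\|f\|_{C^6} \le 1$. We keep the notation $f$ for the function $f(\cdot/K)$ on $\T$, and we set $F = (\Delta f)(\cdot/K)$. Let $(u,c)$ solve \eqref{cell}, so that $|c| \le C$. The estimates below hold for all $f$ simultaneously.

\emph{Step 1.} By Taylor's formula and the rotation invariance, there is a number $D' = O(\eta)$ such that
$$
(I-\rho_\ell)f = -DK^{-2}F + O(K^{-3}), \qquad \ov Af = D'K^{-2}F + O(K^{-3}).
$$
Let $s^* = \ov\tau/(D+D')$, which is $s+O(\eta)$. On $\cE_1$, equation \eqref{coarse} gives
\begin{equation}
\label{error}
(I-\rho_\ell-A)(u-s^*f) = r + cK^{-2}\tau + e + e_b,
\end{equation}
where
$$
r = s^*A'f - K^{-2}\tau'F, \qquad \|e\|_* \le C\lambda^\delta/K, \qquad e_b = (A_\ell-A)u.
$$
The term $e$ contains the Taylor remainders and the difference between $K^{-2}\cT_\ell(F-c)$ and $K^{-2}\tau(F-c)$. This difference is $O(\lambda^\delta K^{-3})$ at good points, and $O(\lambda^\delta K^{-2})$ at bad points.

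If there is a bad point $x_0$, we let $J$ be the oscillation of $u$ on $B(x_0,20)$. Then $e_b$ is supported in $B(x_0,13)$, and $|e_b| \le 2J$. Otherwise, $e_b=0$ and we set $J=0$.

\emph{Step 2.} We show that
\begin{equation}
\label{boundr}
\|\cG r\|_\infty + |m(r)| \prec \lambda^{-1/2}.
\end{equation}
We can write
$$
r = s^*W(I-\rho_\ell)f - \left(s^*\ov Af + K^{-2}\tau'F\right).
$$
Here $\|(I-\rho_\ell)f\|_* \le C$, and the term in parentheses has $\|\cdot\|_*$-norm at most $C\eta$. By Corollary~\ref{c:series}, the terms with $n \ge 1$ in $\cG r$ and $m(r)$ add up to $O_\prec(\eta^2)$.

Since $|r| \le C/K$, it remains to estimate $\Gamma r$ and $\int r$. Suppose first that $f$ is fixed, with $\|f\|_{C^2} \le 1$. The field $r$ is centred and equals $s^*b\cdot\nabla f + O(K^{-2})$, where $|\nabla f| \le C/K$ on $\T$. The variance of $\Gamma r(x)$ is an integral over pairs $(z,z')$ at bounded distance. We replace $\Gamma(x-z')\nabla f(z')$ by its value at $z$, and obtain from \eqref{greenbounds} that
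$$
\var(\Gamma r(x)) = (s^*)^2 g\int\Gamma(x-z)^2 \, |\nabla f(z)|^2 \, \dd z + O(\Lambda/K) \le \Lambda/\lambda.
$$
By \eqref{linear}, the $L^p(\P)$ norm of $\Gamma r(x)$ is at most $\Lambda\lambda^{-1/2}$. Using a net, we bound that of $\|\Gamma r\|_\infty$ by $K^{C/p}\Lambda\lambda^{-1/2}$, where the exponent $C$ does not depend on $p$. The same holds for $\int r$.

To obtain a bound for all $f$ at once, we apply this to each Fourier mode. The mode $k$ has $C^2$ norm at most $C|k|^2$, and its coefficient in $f$ is at most $C|k|^{-6}$. Summing over $k$ and taking $p$ large proves \eqref{boundr}.

\emph{Step 3.} We apply \eqref{solve} to \eqref{error}. Since $K^{-2}m(\tau) = Ds+O_\prec(\eta)$, the first identity gives
\begin{equation}
\label{boundc}
c \prec \lambda^{-1/2} + J.
\end{equation}
Moreover, $K^{-2}\cG\tau$ is a constant plus $O_\prec(\eta)$, and $\cG e_b = e_b+\Gamma e_b+O_\prec(\eta J)$. After adding a constant to $u$, the second identity gives
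\begin{equation}
\label{boundu}
u = s^*f + e_b + \Gamma e_b + O_\prec(\lambda^{-1/2}+\eta J)
\end{equation}
uniformly on $\T$.

We now bound $J$ using the maximum principle for the original walk. We have $|\L u| \le C/L^2$, and the mean exit time from $B(x_0,R_1)$ is at most $\lambda^\delta\ell^2$. Hence $J$ exceeds the oscillation of $u$ on $\{R_1 \le |x-x_0| \le R_1+1\}$ by at most $C\lambda^\delta K^{-2}$. On this annulus, $e_b$ vanishes and the oscillation of $f$ is $O(1/K)$. By \eqref{boundu} and \eqref{radial},
$$
J \le \tfrac12 J + O_\prec(\lambda^{-1/2}+\eta J).
$$
Therefore $J \prec \lambda^{-1/2}$.

By \eqref{boundc}, \eqref{boundu} and \eqref{probaE}, the environment $\omega^L$ is thus $(s^*,\lambda^{-1/2+\delta/2})$-accurate outside an event of probability $C\lambda^{-158}$. This implies that $|s_L-s^*| \le C\lambda^{-1/2+\delta/2}$, and \eqref{Hacc} follows for $L_0$ large.
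\end{proof}

\section{Limit theorems}
\label{s:limit}

\begin{prop}
\label{p:induction}
There exist $L_0$ and $\eps>0$, depending only on $\kappa$ and $\delta$, such that under assumption $(\mathfrak S_\eps)$, property $\mathrm H(L)$ holds for every $L \ge L_0$. Moreover, there exists $s_\infty \in [3,5]$ such that
\begin{equation}
\label{convs}
|s_L-s_\infty| \le C(\ln L)^{-1/2+4\delta}.
\end{equation}
\end{prop}
\begin{proof}
We first choose $L_0$, and then $\eps$. For the simple random walk on the torus, the inverse of $L^2\L$ on functions of mean zero is bounded in the supremum norm, uniformly in $L$. By Taylor's formula, this environment is $(4,C/L^2)$-accurate. For fixed $L$, the solution of \eqref{cell} and the velocity depend continuously on the environment. Increasing the absolute constant $r_*$ if necessary, we can thus choose $\eps$ so small that \eqref{hyptraps} holds for $r_* \le r \le L_0$, and that $\mathrm H(L)$ and $|s_L-4| \le 1/2$ hold for $L_0 \le L \le L_0^2$.

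Let $L>L_0^2$, assume \eqref{standing}, and let $L' = \lceil L/2 \rceil$. Inequality \eqref{Hacc} is Proposition~\ref{p:accuracy}. Proposition~\ref{p:diffusivity} gives
$$
|s_L-s_{L'}| \le \lambda^{-3/2+4\delta}.
$$
We sum these bounds over successive halvings, until the scale falls in $[L_0,L_0^2]$. This shows that $|s_L-4| \le 1$.

Let $h = \ln(L/L') \in [1/2,1]$ and $\lambda' = \lambda-h$. Since $s \ge 3$, equation \eqref{flowV} gives $V_L \le V_{L'} - 0.7\,hV_{L'}^2 + \lambda^{-9/4}$. The right-hand side is increasing in $V_{L'} \in [0,2/\lambda']$, so that
$$
V_L \le \frac{2}{\lambda'} - \frac{2.8\,h}{\lambda'^2} + \lambda^{-9/4} \le \frac{2}{\lambda'} - \frac{2h}{\lambda'^2} \le \frac2\lambda.
$$
This proves $\mathrm H(L)$. Proposition~\ref{p:diffusivity} now applies to all $L>L_0^2$ and all $L' \in [L/2,L]$, and \eqref{convs} follows by summation.
\end{proof}

We set $\ov\sigma^2 = 2/s_\infty$.

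\begin{proof}[Proof of Theorem~\ref{main:ip}]
We take $\delta=1/100$. By \eqref{Hacc} and the Borel--Cantelli lemma, almost surely, $\omega^L$ is $(s_L,\eta_L)$-accurate for every large enough power of two $L$. Fix such an environment and a number $R$. For each $n$, let $L$ be the power of two in $[R\sqrt n,2R\sqrt n)$. We apply Lemma~\ref{l:BM} along subsequences on which $L/\sqrt n$ converges. It shows that, in the environment $\omega^L$, the process $(n^{-1/2}X_{\lfloor nt \rfloor})$ converges in law to the Brownian motion with generator $s_\infty^{-1}\Delta$.

The walks in $\omega$ and in $\omega^L$ coincide until they leave $B(0,R\sqrt n/2)$. On a bounded interval of rescaled time, the limiting probability that this happens tends to $0$ as $R$ tends to infinity. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:rate}]
We choose $\delta$ such that $5\delta \le 1/2-\gamma$. The first claim follows from \eqref{Hacc} and \eqref{convs}.

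For the second, let $x_j = V_{2^j}\ln 2^j \in [0,2]$, and let $\Psi$ be a primitive of $x \mapsto x - s_\infty^2x^2/(4\pi)$. By \eqref{flowV} and \eqref{convs},
$$
x_{j+1} = x_j + j^{-1}\Psi'(x_j) + O(j^{-5/4}).
$$
Hence $\Psi(x_{j+1})-\Psi(x_j) = j^{-1}\Psi'(x_j)^2+O(j^{-5/4})$, and the series $\sum j^{-1}\Psi'(x_j)^2$ converges. Since $x_{j+1}-x_j = O(1/j)$, it follows that $\Psi'(x_j)$ tends to $0$, and that $x_j$ converges to a zero of $\Psi'$. These zeros are $0$ and $4\pi/s_\infty^2 = \pi\ov\sigma^4$. Equation \eqref{flowV} extends the convergence to all $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:env}]
We take $\delta = 1/100$ and assume that $|\varphi| \le 1$. Let $(u_L,c_L)$ solve \eqref{cell} with $F(x) = \varphi(\theta_x\omega^L)$, where $u_L$ has mean zero. Note that $|c_L| \le 1$.

In the setting of section~\ref{s:expansion}, let $\xi(x)$ be equal to $\cT_\ell F(x)$ if $\|\cT_\ell(x)\| \le 2\lambda^\delta$, and to $0$ otherwise. This field is local for $L$ large. On $\cE_0$, we have
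$$
(I-\rho_\ell-A)u_{L'} = -K^{-2}(\xi-c_{L'}\tau).
$$
By \eqref{solve} and Corollary~\ref{c:average}, $c_{L'} = \ov m(\xi)/Z + O_\prec(\lambda^\delta\eta^3)$ for all $L' \in [L/2,L]$. Summing over scales, we see that $\E[c_L]$ converges to some number $\Q[\varphi]$, and that
\begin{equation}
\label{convc}
\E\left[(c_L-\Q[\varphi])^2\right] \le C\lambda^{-1/2}.
\end{equation}
The functional $\Q$ is linear, positive and normalized. As $\Omega$ is compact, it is given by a probability measure. This measure is invariant, because $c_L$ is the mean of $F$ under an invariant probability of the periodized walk.

On $\cE_0$, we also have $u_L = -K^{-2}\cG(\xi-c_L\tau)$. The terms with $n \ge 1$ in this series add up to $O_\prec(\lambda^\delta\eta)$. Since $\Gamma$ vanishes on constants, the term $n=0$ is $O_\prec(\lambda^\delta/K)$ uniformly on $\T$, by \eqref{linear} and a union bound over a net. Therefore, outside an event of probability $C\lambda^{-79}$, we have $\|u_L\|_\infty \le \lambda^{-2/5}$, and $\omega^L$ is $(s_L,\eta_L)$-accurate. We assume that this is the case.

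Given $n$, let $L = \lceil n^{1/2}(\ln n)^{1/10} \rceil$ and $\mu = n/L^2$, so that $\mu$ is of order $\lambda^{-1/5}$. For the walk in $\omega^L$,
\begin{equation}
\label{ergodic}
\frac1n\sum_{k<n}(F(X_k)-c_L) = \frac1\mu\left(u_L(X_n)-u_L(X_0)-M_n\right),
\end{equation}
where $M$ is a martingale started from $0$. The conditional variance of its increment at time $k$ is at most $(\L(u_L^2)-2u_L\L u_L)(X_k)$. Hence the second moment of $M_n$ is at most $\|u_L\|_\infty^2+4\mu\|u_L\|_\infty$, and that of \eqref{ergodic} is at most $C\lambda^{-1/5}$.

Finally, let $f \ge 0$ be a smooth function on $\R^2/\Z^2$ which vanishes at the origin and equals $1$ outside $B(0,1/8)$. We apply optional stopping to the function associated with $f$ by accuracy. It shows that the walk leaves $B(0,L/8)$ by time $n$ with probability at most $C(\eta_L+\mu)$. Until then, the walks in $\omega$ and in $\omega^L$ coincide and see the same values of $\varphi$. Together with \eqref{convc}, this completes the proof.
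\end{proof}

\end{document}
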